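\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\wcom}{\widehat{\mathbb{C}}}
\newcommand{\dis}{\mathbb{D}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title[Hyperbolic components and connectivity]{Homotopy classification of hyperbolic rational maps and the connectivity of their Fatou components}
\author{Claude}
\date{Autonomous unpublished manuscript}

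\begin{document}

\begin{abstract}
We classify the hyperbolic components of the space of rational maps of any degree, with no assumption on the Julia set. Two hyperbolic maps lie in the same component if and only if, up to a homeomorphism of the sphere, they coincide near the Julia set and are homotopic on the Fatou set. Homotopy data of this kind come from a rational map exactly when they have no Thurston obstruction. The main tool is a deformation of continuous maps into branched coverings along a foliation by pseudoholomorphic spheres. As applications, we determine which sets occur as the finite connectivities $m\geq3$ of the Fatou components of a hyperbolic map, and we show that the least degree needed for connectivity $n$ is $(\log n)^{1+o(1)}$ for almost all $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:\wcom\to\wcom$ be a rational map of degree $d\geq 2$. Its Fatou set $\Omega_f$ is the largest open set on which the iterates of $f$ form a normal family, and its Julia set is $J_f=\wcom\setminus\Omega_f$. Each component of $\Omega_f$, or Fatou component, is sent properly onto another one and is eventually periodic \cite{Su}. The map $f$ is hyperbolic if all its critical orbits converge to attracting cycles. Such maps form an open subset of the space $\mathrm{Rat}_d$ of maps of degree $d$, whose connected components are the hyperbolic components. Background can be found in \cite{Bea,BF}.

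The Julia set is disconnected exactly when some Fatou component has connectivity larger than $1$, that is, more than one boundary component. For a periodic component the only possible values are $1$, $2$ and $\infty$. Baker, Kotus and L\"u \cite{BKL} showed that every finite value $n$ is taken by a preperiodic component of some rational map, and explicit examples were given in \cite{QG,Sti}. The degree of these maps increases with $n$. Canela \cite{Can1,Can2} found hyperbolic maps of degree $6$ with infinitely many different finite connectivities in one dynamical plane. For a larger family of singular perturbations, Canela, Jarque and Paraschiv \cite{CJP} studied which values are attained. This raises the question of which sets of connectivities are possible, and in which degree.

Behind this question lies a more basic one: what are the hyperbolic components? If the Julia set is connected, the component contains a postcritically finite map, unique up to conjugacy \cite{McM,Mil}, and these maps are classified by Thurston's theorem \cite{DH}. If it is disconnected there is no such centre. Cui and Tan \cite{CT} and Zhang and Jiang \cite{ZJ} extended Thurston's theorem to individual hyperbolic maps, but their invariant records the infinite critical orbits and varies inside a component. Wang and Yin \cite{WY} described the components whose Julia sets are Cantor sets of circles, and DeMarco and Pilgrim \cite{DP} classified polynomial basins of infinity. When all Fatou components are finitely connected, Luo \cite{Luo} gave a model which determines the map up to conjugacy on the Julia set. He observed that one such conjugacy class may contain several hyperbolic components, and that it was unclear how to model a general component.

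Our main goal is a classification valid for all hyperbolic components. It forgets the critical points altogether. By a \emph{surface} we mean a compact subset of $\wcom$, not necessarily connected, bounded by finitely many disjoint smooth Jordan curves.

\begin{defin}\label{defmodel}
A \emph{model} of degree $d\geq2$ is a pair $(F,X)$, where $F:\wcom\to\wcom$ is a continuous map and $\emptyset\neq X\neq\wcom$ is a surface, with the following properties.
\begin{enumerate}[(M1)]
\item $F^{-1}(X)\subset\inte X$, and $F:F^{-1}(X)\to X$ is a smooth orientation-preserving covering of degree $d$ which expands some Riemannian metric on $X$.
\item There is a finite union $B\subset\wcom\setminus X$ of disjoint smooth closed disks such that $F(B)\subset\inte B$ and $F^n(\wcom\setminus X)\subset B$ for some $n$.
\end{enumerate}
We put $J_F=\bigcap_n F^{-n}(X)$ and $\Omega_F=\wcom\setminus J_F$. Two models $F$ and $G$ are \emph{equivalent} if there is an orientation-preserving homeomorphism $h$ of $\wcom$, with $h(J_F)=J_G$, such that $h^{-1}\circ G\circ h$ is joined to $F$ by a homotopy which is stationary on a neighbourhood of $J_F$ and sends $\Omega_F$ into itself at all times.
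\end{defin}

Every hyperbolic rational map is a model. One takes for $X$ the complement of a deep preimage of small open disks around the attracting cycles. Away from $J_F$, neither a model nor the maps in the homotopy need be branched coverings.

\begin{thmA}
Two hyperbolic rational maps belong to the same hyperbolic component if and only if they are equivalent.
\end{thmA}

To say which models occur, consider a finite family $m$ of disjoint Jordan curves in $X$ with positive weights. Let $F^*m$ be the family of their preimages, where a curve which covers $\gamma$ with degree $k$ gets $1/k$ times the weight of $\gamma$. We write $F^*m\geq m$ if every free homotopy class of $X$ has at least as much total weight in $F^*m$ as in $m$. We call $m$ an \emph{obstruction} if it is non-empty, none of its curves is null-homotopic in $X$, and $F^*m\geq m$.

\begin{thmB}
A model is equivalent to a hyperbolic rational map if and only if it has no obstruction. Consequently, the hyperbolic components of $\mathrm{Rat}_d$ are in bijection with the equivalence classes of unobstructed models of degree $d$.
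\end{thmB}

The class of a model is determined by finitely many combinatorial data (see Remark~\ref{remfinite}). If $J_f$ is connected, all Fatou components are disks and equivalence is just conjugacy near the Julia set, so that Theorem~A reduces to a result of \cite{McM}.

Continuous maps are easy to build, and Theorem~B allows us to answer the questions on connectivity. Let $\Sigma(f)$ be the set of integers $m\geq3$ such that $f$ has a Fatou component of connectivity $m$.

\begin{thmC}
A set $\Sigma$ equals $\Sigma(f)$ for some hyperbolic rational map $f$ if and only if it is a finite, possibly empty, union of sets of the form
$$\{\,2+a\,b_1^{i_1}\cdots b_k^{i_k}\;:\; i_1,\dots,i_k\geq0\,\},$$
where $a\geq1$, $k\geq0$ and $b_1,\dots,b_k\geq2$ are integers.
\end{thmC}

We make no claim about $\Sigma(f)$ as a whole when $f$ is not hyperbolic. The last result, however, concerns all rational maps. Let $d(n)$ be the least degree of a rational map with a Fatou component of connectivity $n$.

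\begin{thmD}
For every $n\geq 1$ we have $d(n)\leq 2\lceil\log_2 n\rceil+2$. For all $n$ outside a set of density zero we have $d(n)\geq \log n/(\log\log n)^2$.
\end{thmD}

For maps between surfaces, with no dynamics, deformation to a branched covering was studied by Edmonds \cite{Ed} and by Gabai and Kazez \cite{GK}. Here the deformation has to be continuous in a parameter and has to preserve the attraction in (M2). We make the graph of $F$ pseudoholomorphic in $\wcom\times\wcom$ and project it along Gromov's foliation by spheres \cite{Gr}. Attraction survives if the source is first stretched along a Lyapunov function. A related nonlinear $\bar\partial$-equation was used by Chirka \cite{Ch} to extend holomorphic motions.

Section~\ref{prelim} collects basic facts on models and the two main theorems that we quote. In Section~\ref{paths} we join equivalent rational maps by a path of models, and in Section~\ref{branched} we turn models into branched coverings. Theorems A and B are proved in Section~\ref{proofAB}, and Theorems C and D in Section~\ref{proofCD}.

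\section{Preliminaries on models}\label{prelim}

Given a model $(F,X)$ we write $X_n=F^{-n}(X)$, $Z_n=\wcom\setminus\inte X_n$ and $Z=Z_0$. We drop the subscript from $J_F$ and $\Omega_F$ when no confusion is possible. Each $(F,X_n)$ is again a model with the same set $J$, and every orbit in $\Omega$ enters $B$. The map $F$ sends each disk of $B$ into another one. We always discard the disks which are not periodic under this correspondence. A component of $\Omega$ then contains at most one disk of $B$, because the disk which contains $F^n(z)$ for large $n$ depends locally constantly on $z$. We denote by $U$ the union of the components of $\Omega$ which meet $B$. All homeomorphisms below preserve orientation.

We start with the usual pullback argument (compare \cite{McM,IS}).

\begin{lemma}\label{pullback}
Let $(F,X)$ and $(G,Y)$ be models. Let $h_0,h_1$ be homeomorphisms of $\wcom$, isotopic relative to $Z$, such that $h_0(X)=Y$, $h_1(X_1)=G^{-1}(Y)$, and $G\circ h_1=h_0\circ F$ on $X_1$. Then there is a homeomorphism $h$ with $h=h_1$ on $Z_1$ and $G\circ h=h\circ F$ on $X_1$.

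If moreover $F$ and $G$ are rational, $h_0$ and $h_1$ are diffeomorphisms, and the isotopy is stationary near $Z$, then $h$ is quasiconformal and is a diffeomorphism on $\Omega_F$.
\end{lemma}

\begin{proof}
Lift the isotopy to $X_1$, starting at $h_1$, and extend it by $h_1$ on $Z_1$. Repeating this gives homeomorphisms $h_n$ with $G\circ h_{n+1}=h_n\circ F$ on $X_1$ and $h_{n+1}=h_n$ on $Z_n$. The tracks of the first isotopy are homotopic in $Y$ to paths of bounded length, and lifting contracts lengths by a definite factor. Hence $h_n$ converges uniformly. By symmetry so does $h_n^{-1}$, and the limit $h$ is a homeomorphism. Under the additional hypotheses the $h_n$ are diffeomorphisms with a common bound on their dilatation, and the sequence is eventually constant on compact subsets of $\Omega_F$.
\end{proof}

\begin{rem}\label{remfinite}
If, in addition, $G\circ h_1$ and $h_0\circ F$ are homotopic as maps $Z_1\to h_0(Z)$ relative to $\partial Z_1$, then $h$ is an equivalence. So the class of a model depends only on the isotopy type of the inclusion and covering $X_1\to X$, and on the homotopy class of $F:Z_1\to Z$ relative to the boundary. The latter amounts to a homomorphism between finitely generated free groupoids.
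\end{rem}

\begin{co}\label{smoothing}
If two hyperbolic rational maps $f$ and $g$ are equivalent, then the equivalence can be chosen quasiconformal on $\wcom$ and a diffeomorphism on $\Omega_f$.
\end{co}

\begin{proof}
Let $h$ be an equivalence, and take $X$ so small that $h$ is a conjugacy near $X$. Approximate $h$ uniformly by a diffeomorphism $h_0$. Near $X_1$ there is a unique smooth embedding $\hat h$ close to $h$ with $g\circ\hat h=h_0\circ f$. Since $Z\cap X_1=\emptyset$, there is a diffeomorphism $h_1$ close to $h$ which equals $h_0$ near $Z$ and $\hat h$ near $X_1$. If the approximation is good enough, $h_0$ and $h_1$ are isotopic relative to a neighbourhood of $Z$. Let $h'$ be given by Lemma~\ref{pullback}. The maps $h'^{-1}\circ g\circ h'$ and $h^{-1}\circ g\circ h$ agree on $X_1$ and are uniformly close on $Z_1$. The homotopy along short geodesics shows that $h'$ is an equivalence.
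\end{proof}

\begin{lemma}\label{obstr}
Let $(F,X)$ be a model.
\begin{enumerate}[a)]
\item $(F,X)$ has an obstruction if and only if $(F,X_1)$ has one.
\item If $F$ is holomorphic for some complex structure on a neighbourhood of $J$, then there is no obstruction.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m$ is an obstruction in $X$, then lifting homotopies shows that $F^*m$ is an obstruction in $X_1$. Conversely, let $m$ be an obstruction in $X_1$. Curves which are null-homotopic in $X$ have preimages which are null-homotopic in $X_1$. So not all curves of $m$ are of this kind, and the remaining ones form an obstruction in $X$.

For b), we may assume by a) that the complex structure is defined near $X$. Let $m$ be an obstruction, with one curve $\gamma$ of weight $m_\gamma$ in each homotopy class. Let $t$ be the largest number such that $\inte X$ contains disjoint annuli in these classes with moduli at least $tm_\gamma$. By Strebel's theorem on prescribed ratios of moduli \cite[\S\S20--21]{Str}, this maximum exists, and there is a component of $X$ in which every such system of annuli has dense union. Pull one such system back by $F$, and replace the annuli homotopic to $\gamma$ by the smallest annulus in $X$ which contains them. By Gr\"otzsch's inequality the new annuli have moduli at least $tm_\gamma$. They are disjoint and avoid a neighbourhood of $\partial X$, which is a contradiction.
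\end{proof}

For a branched covering $G$ of the sphere, let $P_G$ be the closure of the union of the orbits of its critical values, and let $P_G'$ be the set of accumulation points of $P_G$. A \emph{Thurston obstruction} is a non-empty weighted family $m$ of disjoint Jordan curves in $\wcom\setminus P_G$, each with at least two points of $P_G$ on either side, such that $G^*m\geq m$ in $\wcom\setminus P_G$.

\begin{thm}[{\cite[Theorem 1.1]{CT}, see also \cite{ZJ}}]\label{cuitan}
Let $G$ be a branched covering of $\wcom$ of degree at least $2$. Assume that $P_G'$ is a non-empty finite union of cycles, that $G$ is holomorphic near them, and that they are attracting. If $G$ has no Thurston obstruction, then there are a rational map $g$ and homeomorphisms $\phi_0,\phi_1$ with $g\circ\phi_1=\phi_0\circ G$, which are holomorphic near $P_G'$ and isotopic relative to the union of $P_G$ and a neighbourhood of $P_G'$.
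\end{thm}

Recall that a symplectic form $\omega$ tames an almost complex structure $I$ if $\omega(\zeta,I\zeta)>0$ for all tangent vectors $\zeta\neq0$.

\begin{thm}[{\cite[2.4.A]{Gr}, see also \cite[\S\S9.4--9.5]{MS}}]\label{gromov}
Let $\omega_1,\omega_2$ be area forms on $\wcom$ with the same total area. Let $I$ be a smooth almost complex structure on $\wcom\times\wcom$ tamed by $\omega_1\oplus\omega_2$. In each of the classes $[\wcom\times\mathrm{pt}]$ and $[\mathrm{pt}\times\wcom]$ there is exactly one $I$-holomorphic sphere through every point. These spheres form two smooth foliations, and each leaf of one meets each leaf of the other once and transversally. The foliations depend continuously on $I$ in the $C^\infty$ topology.
\end{thm}

\section{Paths of models}\label{paths}

The maps in the homotopy of Definition~\ref{defmodel} may have arbitrary dynamics on $\Omega$. In this section we arrange that all of them satisfy (M2). This is a real issue when a periodic Fatou component is infinitely connected. We handle it by pushing the maps into a nested sequence of convex cores.

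We call a path of models $(F_s,X)$, $s\in[0,1]$, \emph{regular} if the maps $F_s$ are smooth and depend continuously on $s$ in the $C^\infty$ topology, if $X_1$ and $F_s|_{X_1}$ do not depend on $s$, and if (M2) holds for one union $B$ of round disks independent of $s$.

\begin{propo}\label{path}
Let $g_0=f$ and $g_1$ be equivalent hyperbolic rational maps. Then there is a regular path $(F_s,X)$ with $F_s=f$ on $X_1$ such that, for $s=0,1$, we have $F_s=h_s^{-1}\circ g_s\circ h_s$, where $h_s$ is quasiconformal and is a diffeomorphism on $\Omega_f$.
\end{propo}

\begin{proof}
Let $h$ be given by Corollary~\ref{smoothing}, and let $F_s$ be a homotopy from $f$ to $h^{-1}\circ g_1\circ h$ which preserves $\Omega$ and equals $f$ outside a compact set $Q\subset\Omega$. All the $F_s$ act as $f$ does on the set of components of $\Omega$. So it suffices to control the orbits in $U$, the union of the periodic Fatou components of $f$.

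\emph{The cores.} Let $Y_0$ be a union of small closed disks, one around each attracting periodic point, with $f(Y_0)\subset\inte Y_0$ and with boundary disjoint from the critical orbits. Let $Y_n$ be the union of the components of $f^{-n}(Y_0)$ which meet $Y_0$. These surfaces exhaust $U$ and have one component in each component of $U$. Every complementary disk of a component of $Y_n$ meets $J$, since its image under $f^n$ contains the exterior of a disk of $Y_0$. Hence the boundary curves of a component of $Y_n$ are essential in $U$ unless it is a disk, and are pairwise non-homotopic unless it is an annulus.

Fix $M$ with $Q\cap U\subset Y_M$ and $F_s(Q\cap U)\subset Y_{M-1}$ for all $s$. Then $F_s(Y_n)\subset Y_{n-1}$ for $n\geq M$. On $W=\inte Y_M$, join the standard complex structure to its pullback under $h$ by a path of smooth structures, and let $\sigma_s$ be the corresponding hyperbolic metrics. For $s=0,1$ the map $F_s:W\to W$ is holomorphic with relatively compact image, so it contracts $\sigma_s$ uniformly.

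All that follows is done on each component of $W$, with the periodic point of $f$ as base point. Let $\wt W$ be the universal cover, and put $\Gamma_n=\pi_1(Y_n)$. Then
$$1=\Gamma_0\subset\dots\subset\Gamma_M\qquad\text{and}\qquad f_*\Gamma_n\subset\Gamma_{n-1}.$$
Continuing the based lift of $f$ along the homotopy gives lifts with $\wt F_s\circ\gamma=f_*(\gamma)\circ\wt F_s$ for $\gamma\in\Gamma_M$.

For $n<M$ we define closed $\sigma_s$-convex sets $\wt C_n\subset\wt W$. If $\Gamma_n\neq1$, then $\wt C_n$ is the convex hull of the limit set of $\Gamma_n$. If $\Gamma_n=1$, it is a single point: the nearest point projection of the base point to the first of these hulls, or the base point itself if there is none. We set $\wt C_{-1}=\wt C_0$. These sets increase with $n$, and $\wt C_n$ is $\Gamma_n$-invariant. By the properties of $\partial Y_n$, the quotient $C_n=\wt C_n/\Gamma_n$ embeds in $W$ as a point, a simple closed geodesic, or a compact surface with geodesic boundary. It moves continuously with $s$.

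Choose $\varepsilon>0$, independent of $s$, so that the closed $2^{n+1}\varepsilon$-neighbourhood of $\wt C_n$ is disjoint from its translates under $\Gamma_M\setminus\Gamma_n$ for each $n<M$. Let $\wt N_n$ be the $2^n\varepsilon$-neighbourhood of $\wt C_n$, and let $N_n$ be its image in $W$. Let $\rho_n$ be a cut-off function of the distance to $C_n$ which is $1$ on $N_n$ and $0$ outside the $2^{n+1}\varepsilon$-neighbourhood. For $n=M$ put $N_M=W$, and let $\rho_M$ be $1$ on $Y_M$ and $0$ outside a collar neighbourhood of $Y_M$ in $\inte Y_{M+1}$.

\emph{The deformation.} We deform each $F_s$ in stages $n=M,M-1,\dots,0$. Let $F$ be the map at the start of stage $n$, and let $\tilde z$ lie in the $\Gamma_n$-invariant lift of the support of $\rho_n$. At time $t\in[0,1]$ we move $\wt F(\tilde z)$ a fraction $t\rho_n(z)$ of the way along the geodesic to its nearest point in $\wt C_{n-1}$. This is equivariant because $f_*\Gamma_n$ preserves $\wt C_{n-1}$. So it defines a homotopy of $F$, continuous in $s$.

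At the end of stage $n$ we have $\wt F(\wt N_n)\subset\wt C_{n-1}$. This remains true during each later stage $l<n$. Indeed, the image of a point of $\wt N_n$ is then moved only towards sets $f_*(\gamma)\wt C_{l-1}$ with $\gamma\in\Gamma_n$, and these lie in the convex set $\wt C_{n-1}$. The inclusions $F(Y_n)\subset Y_{n-1}$ for $n>M$ are never affected. Therefore, after the last stage, every orbit in $U$ lands on the finite set $C_0$, near which $F$ is locally constant.

Now let $s\in\{0,1\}$. In the hyperbolic plane, moving all points a fixed fraction of the way towards a convex set is a $1$-Lipschitz map. By induction, $\wt F$ is a uniform contraction on $\wt N_n$ throughout stage $n$. If $n<M$, it sends $\wt N_n$ into $\wt C_n$, and every orbit in $U$ enters $C_n$. Apply the contraction principle on $\wt C_n$, or on $\wt W$ if $n=M$. We find that at each time every component of $U$ contains one periodic point whose cycle attracts the whole component, and that $F$ is a contraction near that point.

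Run the deformation for $s=0$, then let $s$ go from $0$ to $1$ at the final time, and then undo the deformation for $s=1$. Along this path the attracting cycles move continuously. The closed hyperbolic disks of a small fixed radius around them are mapped into their interiors and absorb all orbits in $\Omega$. After conjugating by a path of diffeomorphisms compactly supported in $U$, these disks form a fixed union $B$ of round disks.

All the maps of the path equal $f$ outside one compact subset of $\Omega$, so they are models for a common small surface $X$. Finally, (M2) is stable under uniformly small perturbations. We may thus smooth the maps on that compact set without changing the two ends of the path.
\end{proof}

\section{From models to branched coverings}\label{branched}

This section contains the key step of the paper.

\begin{propo}\label{correction}
Let $(F_s,X)$ be a regular path of models, and let $\tau_s$ be a continuous path of smooth complex structures on $\wcom$. Then there is a regular path $(\wh F_s,X_1)$ of uniformly quasiregular maps with the following properties.
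\begin{enumerate}[a)]
\item $\wh F_s^{-1}(X_1)=X_2$, and $\wh F_s$ is homotopic to $F_s$, relative to $X_2$, through maps which preserve $\Omega$.
\item Condition \textup{(M2)} holds for $\wh F_s$ with a union of round disks $\wh B\subset\inte B$.
\item If $s\in\{0,1\}$ and $F_s$ is holomorphic from some smooth complex structure to $\tau_s$, then $\wh F_s=F_s$.
\end{enumerate}
\end{propo}

We first choose a Lyapunov function, then define $\wh F_s$, and finally check that it is attracting. Every object below is continuous in $s$ and every constant is independent of $s$, so we mostly omit the index. Distances are spherical.

\subsection*{The Lyapunov function}
Let $\beta:\wcom\to[0,1]$ be a smooth function which equals $1$ outside $\inte B$. On each disk of $B$ we take it radial, equal to $0$ on a concentric disk, and strictly increasing beyond that disk. We choose it so that $F_s(B)$ lies in the interior of $\{\beta=0\}$. On $U$ put
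$$v=\sum_{n\geq0}\beta\circ F^n .$$
This sum is locally finite. We have $v=\beta$ on $B$ and $v\geq1$ elsewhere, $v\to\infty$ at $\partial U$, and $v\circ F=\max(v-1,0)$.

For $c\geq0$, let $S(c)$ be the union of the components of $\{v\leq c\}$ which contain the centres of the disks of $B$. It has one compact component in each component of $U$, and it is a union of round disks if $c<1$. Moreover,
\begin{equation}\label{descend}
F\big(S(c+\tfrac12)\big)\subset S(c-\tfrac12)\qquad\text{for } c\geq\tfrac12 .
\end{equation}
Fix an integer $c_0\geq1$ with $U\setminus X_1\subset S(c_0)$. We now truncate $v$ smoothly above the level $c_0+1$ and extend it by a constant to a smooth function on $\wcom$, still called $v$.

Fix $r>0$ smaller than $\dist(J,\partial X_1)$ and $\dist(X_1,\partial X)$, and with $r\max|\nabla v|<1/8$. Then
\begin{equation}\label{margin}
\text{the closed $r$-neighbourhood of $S(c)$ lies in $S(c+\tfrac18)$, for $0\leq c\leq c_0$.}
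\end{equation}

For $L\geq1$, let $j_L$ be the complex structure of the metric obtained by adding $L^2dv^2$ to the spherical metric. The Dirichlet energy of $v$ for this structure is
\begin{equation}\label{energy}
\mathcal E(v)=\int_{\wcom}\frac{|\nabla v|^2}{\sqrt{1+L^2|\nabla v|^2}}\leq\frac1L\int_{\wcom}|\nabla v|=O(1/L),
\end{equation}
where the gradient and the area are spherical. We will take $L$ large.

\subsection*{The foliation}
Choose smooth complex structures $\tau_s'$ on $\wcom$ with $\tau_s'=F_s^*\tau_s$ on $X_1$. In the situation of c), take for $\tau'_s$ the structure which makes $F_s$ holomorphic. Let $\kappa(z,w)\in[0,1]$ be a smooth function which is $1$ on the graph of $F$ and is supported in $\{\dist(w,F(z))<r\}$.

We define complex structures $j(z,w)$ on $T_z\wcom$ and $i(z,w)$ on $T_w\wcom$ by interpolating Beltrami coefficients linearly in $\kappa$. Where $\kappa=1$ they are $\tau'$ and $\tau$. Where $\kappa=0$ they are $j_L$ and the standard structure. Put
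$$\nu_0=\kappa\,\Pi\circ(dF\circ\tau'-\tau\circ dF),\qquad \nu=\tfrac12(\nu_0+i\circ\nu_0\circ j),$$
where $\Pi$ is parallel transport from $F(z)$ to $w$. Then $i\nu+\nu j=0$, so
$$I(\xi,\eta)=(j\xi,\;i\eta+\nu\xi)$$
is an almost complex structure on $\wcom\times\wcom$. The vertical spheres $\{z\}\times\wcom$ are $I$-holomorphic. The graph of a map $\varphi$ is $I$-holomorphic exactly when
\begin{equation}\label{CR}
d\varphi\circ j-i\circ d\varphi=\nu\qquad\text{at every point }(z,\varphi(z)).
\end{equation}
By construction $F$ solves \eqref{CR}. Also $\nu(z,w)=0$ if $w\in X_1$, because then either $\kappa=0$ or $F(z)\in X$. So the constants in $X_1$ solve \eqref{CR} as well.

Let $\omega_0$ be the spherical area form. For large $C$, the form $C\omega_0\oplus\omega_0$ tames $I$, and also the structures obtained by replacing $\nu$ by $t\nu$ with $t\in[0,1]$. Adding to the second summand a non-negative form supported in $X_1$ preserves this, since $\nu=0$ there. Thus the two areas can be made equal, and Theorem~\ref{gromov} applies.

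One of its two foliations consists of the vertical spheres. The other therefore consists of graphs of solutions $\varphi:\wcom\to\wcom$ of \eqref{CR}, which we call \emph{leaves}. A leaf is either a constant in $X_1$, or omits $X_1$ and takes all its values in one component $V$ of $\Omega$.

If $V\subset U$, let $V'$ be the component of $U$ with $F(V')\subset V$, and let $z_V$ be the centre of the disk $B\cap V'$. For the other components put $z_V=0$. Let $\varphi$ be the leaf whose graph passes through $(z,w)$. We define
$$\pi(z,w)=\varphi(z_V)\ \text{ if } w\in V,\qquad \pi(z,w)=w\ \text{ if } w\in X_1,\qquad \wh F(z)=\pi(z,F(z)).$$
The map $\pi$ is smooth. Each $\pi(z,\cdot)$ is an orientation-preserving diffeomorphism which fixes $X_1$ pointwise and preserves every $V$.

\begin{lemma}\label{qr}
The maps $\wh F_s$ are uniformly quasiregular and satisfy a) and c).
\end{lemma}

\begin{proof}
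Let $\varphi$ be the leaf through $(z,F(z))$. Since $\pi$ is constant on its graph,
$$d\wh F_z=\partial_w\pi\circ(dF_z-d\varphi_z).$$
Both $F$ and $\varphi$ solve \eqref{CR}, so $dF_z-d\varphi_z$ is complex linear from $j$ to $i$. The dilatations of $j$, $i$ and $\partial_w\pi$ are bounded by compactness. This proves the first claim.

The properties of $\pi$ give $\wh F^{-1}(X_1)=X_2$. When $\nu=0$ all leaves are constant and $\wh F=F$. This gives c), and replacing $\nu$ by $t\nu$ gives the homotopy in a).
\end{proof}

\subsection*{Attraction}
For each component $S$ of $S(c)$, add to $S$ those components of $\wcom\setminus S$ which do not meet $J$. Call the resulting set $\wh S(c)$. It is contained in $U$.

\begin{lemma}\label{confine}
If $L$ is large enough, then $\wh F(S(c))\subset\wh S(c-\tfrac14)$ whenever $\tfrac12\leq c\leq c_0$.
\end{lemma}

\begin{proof}
Let $V$ and $V'$ be as above, take $z_1\in S(c)\cap V'$, and let $\varphi$ be the leaf with $\varphi(z_1)=F(z_1)$. Suppose that $\wh F(z_1)=\varphi(z_V)$ lies in a component $K$ of $\wcom\setminus(S(c-\frac14)\cap V)$ which contains a point $x\in J$. By \eqref{descend}, $\varphi$ is not constant, so it omits the disk of radius $r$ around $x$. We will bound $L$ from above.

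Put $T=S(c-\frac38)\cap V$, and let $\Delta$ be the component of $\wcom\setminus T$ which contains $K$. It is simply connected, and by \eqref{margin} it contains the $r$-neighbourhood of $K$. Let $R:\Delta\to\dis$ be a Riemann map with $R(x)=0$. Let $\mathcal G=-\log|R|$ be the Green function, extended by $0$ outside $\Delta$. There are constants $0<a<A$, depending only on $r$ and $\beta$, such that
$$\mathcal G\leq A\ \text{ on }\varphi(\wcom),\qquad \mathcal G\geq a\ \text{ on }K.$$
The first bound holds because $\Delta$ avoids a disk of $\{\beta=0\}$ and $\varphi$ stays at distance $r$ from $x$. For the second, $\mathcal G$ dominates the Green function of the disk of radius $r$ around $x$. Any point of $K$ is joined to $x$ by a chain of $O(r^{-2})$ disks of radius $r/10$ which meet $K$, and Harnack's inequality applies along the chain.

Let $S'\subset S''$ be the components of $\{v<c+\frac14\}$ and $\{v<c+\frac12\}$ which contain $S(c)\cap V'$. Put $u=\mathcal G\circ\varphi$ on $S''$. If $z\in S''$ and $\varphi(z)\in\Delta$, then $\dist(\varphi(z),F(z))>r$ by \eqref{descend} and \eqref{margin}. Near such a point $\kappa=0$, so $\varphi$ is holomorphic for $j_L$. Thus $u$ is continuous, non-negative, and harmonic where it is positive. It is therefore subharmonic for $j_L$, and
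$$0\leq u\leq A,\qquad u(z_1)=0,\qquad u(z_V)\geq a .$$

Let $\chi$ be the piecewise linear function of $v$ on $S''$ which is $1$ for $v\leq c+\frac14$ and $0$ for $v\geq c+\frac38$. It has compact support. From now on norms and integrals refer to $j_L$. Caccioppoli's inequality gives
\begin{equation}\label{cacc}
E:=\int_{S'}|du|^2\leq4A^2\int_{S''}|d\chi|^2\leq256A^2\,\mathcal E(v).
\end{equation}

Almost every $t\in(0,a)$ is a regular value of $u$. For such $t$ choose a component $\ell_t$ of $\{u=t\}\cap S'$ which meets the connected set $S(c)\cap V'$. There are two cases.

\begin{itemize}
\item The curve $\ell_t$ is closed. Along it $R\circ\varphi$ has constant modulus and strictly monotone argument, so $\int_{\ell_t}|du|\,ds\geq2\pi$. By the coarea formula, these values of $t$ have measure at most $E/2\pi$.
\item The curve $\ell_t$ leaves every compact subset of $S'$. Then the variation of $v$ along $\ell_t$ is at least $1/4$. By the coarea formula, these values of $t$ have measure at most $4\int_{S'}|du\wedge dv|\leq4\sqrt{E\,\mathcal E(v)}$.
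\end{itemize}

With \eqref{cacc} and \eqref{energy} we obtain $a\leq E/2\pi+4\sqrt{E\,\mathcal E(v)}=O(1/L)$. The implied constant does not depend on $s$, $c$ or $z_1$. This is impossible for large $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{correction}]
Fix $L$ as in Lemma~\ref{confine}. By Lemma~\ref{qr}, only b) remains to be proved. We claim that
$$\wh F\big(\wh S(c)\big)\subset\wh S(c-\tfrac14)\qquad\text{for }\tfrac12\leq c\leq c_0 .$$
Let $H$ be one of the domains added to $S(c)\cap V'$, and let $K$ be a component of $\wcom\setminus(S(c-\frac14)\cap V)$ which meets $J$. The map $\wh F$ is open, being quasiregular and non-constant, and $\wh F(\partial H)\cap K=\emptyset$ by Lemma~\ref{confine}. Hence $\wh F(H)\cap K$ is open and closed in $K$. It is not all of $K$, because $\wh F(H)\subset\Omega$. So it is empty, which proves the claim.

Every $\wh F$-orbit in $\Omega$ eventually leaves $X_1$ for good and enters $U$, so it reaches $S(c_0)$. By the claim it then reaches $\wh B=S(\frac12)=\{\beta\leq\frac12\}$. Finally, $\wh F(\wh B)\subset S(\frac14)\subset\inte\wh B$.
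\end{proof}

\section{Hyperbolic components: proof of Theorems A and B}\label{proofAB}

It remains to make the maps of Proposition~\ref{correction} holomorphic. For Theorem~A this is done by a quasiconformal surgery which is continuous in the parameter.

\begin{proof}[Proof of Theorem A]
Let $f$ be hyperbolic. By structural stability (see \cite{McM}), for $g$ near $f$ there are homeomorphisms $k_g$ of $\wcom$, continuous in $g$ and with $k_f=\mathrm{id}$, which conjugate $f$ to $g$ on a fixed neighbourhood of $J_f$. Along a path from $f$ to $g$, the maps $k_g^{-1}\circ g\circ k_g$ form a homotopy as in Definition~\ref{defmodel}. So equivalence classes are open, and each hyperbolic component lies in a single class.

Conversely, let $g_0=f$ and $g_1$ be equivalent, and take $F_s$, $h_0$ and $h_1$ from Proposition~\ref{path}. Choose a path $\tau_s$ of smooth complex structures such that, for $s=0,1$, the structure $\tau_s$ agrees near $Z$ with the pullback of the standard one by $h_s$. For these two values $F_s^*\tau_s$ is smooth on $\wcom$. Indeed, it equals that same pullback near $Z_1$, and $F_s$ is a local diffeomorphism on $X_1$. Proposition~\ref{correction} then gives a path $\wh F_s$ from $F_0$ to $F_1$.

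Choose unions of concentric disks $B^-\Subset\wh B\Subset B^+\subset B$ with $\wh F_s(B^+)\subset\inte B^-$ for all $s$. Identify each disk of $\wh B$ with $\overline\dis$, and let $\rho<1$. Let $\mu_s$ and $\mu_s'$ be the Beltrami coefficients of $\tau_s$ and $\wh F_s^*\tau_s$ on $\{|z|<\rho\}$, extended by $0$. Let $w_s$ and $w_s'$ be the quasiconformal homeomorphisms of $\overline\dis$ with these coefficients which fix $0$ and $1$, and put $\psi_s=(w_s')^{-1}\circ w_s$.

The dilatation of $\psi_s$ has a bound independent of $\rho$ and $s$. By Mori's theorem we can thus choose $\rho$ so that $B^-$ and $\psi_s(B^-)$ lie in $\{|z|<\rho\}$. The coefficients are continuous in $s$ for convergence almost everywhere, so $\psi_s$ is continuous in $s$. On the unit circle the maps $\psi_s$ form a continuous family of analytic diffeomorphisms fixing $1$. We extend them to $B^+$ by interpolating the argument linearly to the identity on $\partial B^+$, and by the identity outside $B^+$. For $s=0,1$ we have $\mu_s=\mu_s'$, and so $\psi_s=\mathrm{id}$.

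The maps $G_s=\wh F_s\circ\psi_s$ are uniformly quasiregular and equal $f$ on $X_2$. They send $B^-$ into its interior, holomorphically for $\tau_s$. Every orbit in $\Omega$ enters $B^-$, and by compactness it spends a uniformly bounded time outside $X_2\cup B^-$. Pulling back $\tau_s|_{B^-}$ by the iterates of $G_s$ therefore gives an invariant complex structure of uniformly bounded dilatation. It is defined almost everywhere, since $J_f$ has zero area. Let $k_s$ be its integrating map fixing $0$, $1$ and $\infty$. Then $k_s\circ G_s\circ k_s^{-1}$ is rational. All its critical orbits enter $k_s(B^-)$, so it is hyperbolic.

If $s_n\to s$, any limit of $k_{s_n}$ is a normalized quasiconformal map which is conformal for $\tau_s$ on $B^-$ and conjugates $G_s$ to a rational map. These properties characterize $k_s$, so $k_s$ is continuous in $s$. For $s=0,1$ the map $k_s\circ h_s^{-1}$ is a M\"obius transformation. We have joined a conjugate of $g_0$ to a conjugate of $g_1$ through hyperbolic maps. As the M\"obius group is connected, $g_0$ and $g_1$ lie in the same hyperbolic component.
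\end{proof}

\begin{proof}[Proof of Theorem B]
Necessity is Lemma~\ref{obstr}~b). Let $(F,X)$ be an unobstructed model. After replacing $X$ by $X_1$, perturbing $F$ away from $J$, and conjugating, we may assume that $F$ is smooth and that the disks of $B$ are round. Apply Proposition~\ref{correction} to the constant path. We get a branched covering $\wh F$ equivalent to $F$.

Take a slightly larger union of disks $B^+\Supset\wh B$ with $\wh F(B^+)\subset\inte\wh B$. In each disk of $\wh B$ there is a small disk which $\wh F$ maps diffeomorphically onto a round disk. Precomposing $\wh F$ with a diffeomorphism supported in $B^+$, we thus obtain a map $G$ which is a M\"obius transformation near each disk of $\wh B$. Then $G$ is injective on $\wh B$, and all orbits in $\Omega$ converge to finitely many attracting cycles in $\wh B$.

Suppose that a critical orbit lands on one of these cycles, and let $y$ be its last point outside the cycle. Then $y\notin\wh B$. Near $y$ we postcompose $G$ with a homeomorphism supported in a tiny disk, so as to move $G(y)$ off the cycle. After finitely many such changes all critical orbits are infinite. The pair $(G,X_1)$ is a model equivalent to $F$, and it is unobstructed by Lemma~\ref{obstr}~a).

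Each of the cycles attracts a critical point. Otherwise the components of $G^{-n}(\wh B)$ which meet that cycle would be nested disks, mapped with degree $1$. For large $n$, their boundaries and the annuli between consecutive ones would lie in $X_1$. These curves are essential in $X_1$, since they separate a point of the cycle from the critical values. With weights $1$ they would form an obstruction. Hence $P_G'$ is the union of all the attracting cycles.

Suppose that $m$ is a Thurston obstruction for $G$. Finitely many homotopies witness the inequality $G^*m\geq m$, and they lie in a compact set disjoint from $P_G$. For large $n$ the preimage of this set under $G^n$ lies in $X_1$. So $m_n=(G^n)^*m$ satisfies $G^*m_n\geq m_n$ in $X_1$. Also $m_n\geq m$ in $\wcom\setminus P_G\supset X_1$, so some curves of $m_n$ are essential in $X_1$. These curves form an obstruction for $(G,X_1)$, a contradiction.

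Theorem~\ref{cuitan} now gives $g$, $\phi_0$ and $\phi_1$. The map $g$ is hyperbolic, since its critical orbits converge to attracting cycles. Lifting the isotopy gives homeomorphisms $\phi_n$ with $g\circ\phi_{n+1}=\phi_n\circ G$. Let $N$ be a union of small open disks around $P_G'$, with $G(\overline N)\subset N$ and $\partial N\cap P_G=\emptyset$, on which the isotopy is stationary. Then $\phi_n$ and $\phi_{n+1}$ are isotopic relative to $G^{-n}(\overline N)$. For large $n$ we apply Lemma~\ref{pullback} to this pair and to the surface $\wcom\setminus G^{-n}(N)$; the first part of that lemma does not use smoothness of the boundary. We obtain a conjugacy between $G$ and $g$ on the whole sphere. Thus $F$ is equivalent to $g$.

The final statement follows from what we have just proved and Theorem~A.
\end{proof}

\section{Connectivity: proof of Theorems C and D}\label{proofCD}

We first derive the restrictions on connectivities, and then build the examples. For a domain $V$ of finite connectivity $m$ we write $e(V)=m-2$. If $V\to V'$ is a branched covering of degree $k$ with $q$ critical points counted with multiplicity, then $V$ is finitely connected if and only if $V'$ is. In that case the Riemann--Hurwitz formula reads
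\begin{equation}\label{RH}
e(V)=k\,e(V')+q .
\end{equation}

The next proof sorts the Fatou components into finitely many types, in the spirit of the treatment of Julia components in \cite{PT}.

\begin{propo}\label{necessary}
If $f$ is hyperbolic, then $\Sigma(f)$ has the form given in Theorem~C.
\end{propo}

\begin{proof}
Call a Fatou component \emph{marked} if it meets $P_f$. There are finitely many marked components, and they include all the periodic ones. Choose a forward invariant surface, contained in their union, whose interior contains $P_f$. Let $O$ be its complement. Then $f^{-1}(O)\subset O$, and $f:f^{-1}(O)\to O$ is a covering.

Let $V$ be an unmarked component of finite connectivity. Its \emph{type} consists of the component $O_V$ of $O$ which contains it, together with the conjugacy class of the image $H_V$ of $\pi_1(V)$ in $\pi_1(O_V)$. After filling in the disks of $O$ bounded by their boundary curves, pairwise disjoint subsurfaces of $O$ fall into finitely many isotopy classes. So there are finitely many types.

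The components of $f^{-1}(V)$ are unmarked. They correspond to the orbits of $H_V$ on a fibre of the covering. The degree of such a component is the size of the orbit, and its type is given by the image of the stabilizer under the inclusion $f^{-1}(O)\subset O$. These data depend only on the type of $V$. We record them as a finite directed graph whose vertices are the types and whose edges are labelled by the degrees.

Every unmarked component is an iterated preimage of one of the finitely many unmarked components whose image is marked. By \eqref{RH} with $q=0$, the numbers $e(V)$ obtained from such a component $V_0$ are $e(V_0)$ times the products of the labels along the paths which start at the type of $V_0$.

The rest is the argument of Parikh \cite{Pa}. By deleting simple cycles, any path can be shortened to a path of bounded length which visits the same vertices. Conversely, any simple cycle through a visited vertex can be inserted any number of times. So the set of products is a finite union of sets $\{a\,b_1^{i_1}\cdots b_k^{i_k}\}$, where $a$ is the product along a short path and the $b_j$ are the products along the simple cycles which meet it. The marked components add finitely many values.
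\end{proof}

\begin{proof}[Proof of the lower bound in Theorem D]
Let $f$ be any rational map of degree at most $d$. Let $V_0$ be a Fatou component of connectivity $n$, where $3\leq n\leq N$, and put $V_j=f^j(V_0)$. There is a first $l$ with $e(V_l)\leq0$. The components $V_0,\dots,V_{l-1}$ are not periodic, so they are distinct and contain at most $2d-2$ critical points in total.

Let $q_j$ be the number of critical points in $V_j$, and let $D_j$ be the degree of $f^j$ on $V_0$. By \eqref{RH},
$$n-2=\sum_{j<l-1}q_jD_j+e(V_{l-1})D_{l-1},\qquad 1\leq e(V_{l-1})\leq q_{l-1}.$$
Since $D_j$ divides $D_{j+1}$, we can write
$$n-2=x_1+x_1x_2+\dots+x_1\cdots x_q,$$
where $q\leq2d-2$, $x_1\cdots x_q\leq N$, and the positive integers $x_i$ have no prime factor larger than $d$.

We count these tuples by Rankin's method. Take $d$ large and put $\sigma=1-1/\log d$. Their number is at most
$$2d\,N^{\sigma}\prod_{p\leq d}(1-p^{-\sigma})^{-2d}\leq N\exp\Big(-\frac{\log N}{\log d}+O(d\log\log d)\Big),$$
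where the product is over primes. Here we used $p^{-\sigma}\leq 3/p$ and $\sum_{p\leq d}1/p=O(\log\log d)$. For $d=\lfloor\log N/(\log\log N)^2\rfloor$ this bound is $o(N)$. Since $\log n/(\log\log n)^2$ is eventually increasing, the claim follows.
\end{proof}

Both families of examples come from one construction. Fix a point $p$ and disjoint closed round disks $E_0,\dots,E_N$ which do not contain it. In each $E_i$ choose finitely many disjoint concentric closed annuli, the outermost one being bounded by $\partial E_i$. Let $X$ be the union of all these annuli. We denote by $Z_*$ the component of $Z$ which contains $p$, and by $D_i$ the central disk of $E_i$.

Let $Y$ be an annulus of $X$, or a disk $E_i$ which contains only one annulus. A \emph{bubble} on $Y$ is a map which collapses each boundary circle of $Y$ to a point, and sends the resulting sphere onto $\wcom$ by a branched covering. We require that it has no critical value in $X$, and that it sends the collapsed circles to $p$.

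We place bubbles so that each annulus of $X$ lies in exactly one of them, and we set $F=p$ everywhere else. The disk $E_0$ always contains a single annulus $R_0$. It carries a bubble of degree $2$, with one critical value in $D_0$ and one in $Z_*$, and with $F(D_0)\subset\inte D_0$.

\begin{lemma}\label{bubbles}
Assume that $F(Z)\cap X=\emptyset$ and that some iterate of $F$ sends $Z$ into $\{p\}\cup D_0$. Assume also that the annuli of $X$ can be ordered as follows: each component of $X_1$ which is essential in an annulus $R$ covers either an earlier annulus or $R$ itself, and the degrees $k$ of those which cover $R$ satisfy $\sum 1/k<1$. Then, after precomposition with a homeomorphism which is the identity on $Z$, the map $F$ is a model equivalent to a hyperbolic rational map.
\end{lemma}

\begin{proof}
Give the annuli of $X$ smooth complex structures, and pull these back to $X_1$. We can choose the moduli inductively so that the components of $X_1$ essential in $R$ have total modulus less than that of $R$. They can then be embedded conformally in $\inte R$, disjointly and in the same order. The inessential components can be embedded conformally in small disks, with the same nesting. The new embedding of $X_1$ differs from the old one by a homeomorphism of $X$ which fixes $\partial X$.

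After this change $F:X_1\to X$ is holomorphic, so it expands the hyperbolic metric of $\inte X$. Thus $(F,X_1)$ is a model, where $B$ consists of a disk around $p$ and a disk in $D_0$. Lemma~\ref{obstr}~b) and Theorem~B finish the proof.
\end{proof}

The connectivities of the rational map can then be read off from $\Omega_F$. The component $U_0$ of $\Omega_F$ which contains $D_0$ is an increasing union of disks, since the bubble on $E_0$ has only one critical value in it. So $U_0$ is simply connected.

\begin{proof}[Proof of the upper bound in Theorem D]
Let $N=\lceil\log_2n\rceil$ and $m_j=\lceil n/2^{N-j}\rceil$. Then $m_0=1$, $m_N=n$, and $m_j$ is either $2m_{j-1}$ or $2m_{j-1}-1$.

For $1\leq j\leq N$, let $E_j$ contain a single annulus $R_j$ and carry a bubble of degree $2$ with $F(D_j)\subset\inte D_{j-1}$. We put one critical value in $D_{j-1}$. We put the other in $D_{j-1}$ if $m_j$ is even, and in $Z_*$ if $m_j$ is odd. The only component of $X_1$ essential in $R_j$ covers $R_{j-1}$. The only one essential in $R_0$ covers $R_0$, with degree $2$. Hence Lemma~\ref{bubbles} applies and gives a rational map of degree $2N+2$.

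The component $U_j\supset D_j$ of $\Omega_F$ is a double cover of $U_{j-1}$. It has two critical points if $m_j$ is even, and one if $m_j$ is odd. By \eqref{RH} and induction, $U_j$ has connectivity $m_j$.
\end{proof}

\begin{proof}[Proof of Theorem C]
One implication is Proposition~\ref{necessary}. The empty set is $\Sigma(z^2)$. So let $\Sigma$ be a union of $N\geq1$ sets of the given form. We devote the disk $E_i$ to the $i$-th set, and we describe the construction for one of them, with data $a,b_1,\dots,b_k$. Let $E_i$ contain annuli $A_0,\dots,A_k$, numbered from the outside in.

On $A_0$ we put a bubble of degree $a+2$ with all its critical values in $D_0$. Exactly two components of $X_1$ are essential in $A_0$, and they cover $R_0$ with degree $1$.

For $j\geq1$ write $b=b_j$. On $A_j$ we put a bubble given by the covering
$$w=z^{b}+z^{-b^2}.$$
We identify its target with $\wcom$ so that $A_j$ corresponds to $\{\rho\leq|w|\leq2\rho\}$ for some large $\rho$. We arrange that $w=\infty$ lies in the component of $Z$ between $A_{j-1}$ and $A_j$, and that the finite critical values lie in the component of $Z$ just inside $A_j$. The preimage of $\{|w|>2\rho\}$ consists of two disks. We take the two collapsed circles to be preimages of $p$, one in each of these disks.

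Then two components of $X_1$ essential in $A_j$ cover $A_j$, with degrees $b$ and $b^2$. For each $l<j$, two more cover $A_l$ with degree $1$. All the other components of $X_1$ in $A_j$ are inessential and have degree $1$. Since $1/b+1/b^2<1$, Lemma~\ref{bubbles} applies and gives a hyperbolic map $f$. We now compute $\Sigma(f)$.

The component of $\Omega_F$ which contains $Z_*$ is multiply connected, because both $E_0$ and $E_1$ meet $J_F$. It corresponds to an invariant attracting basin of $f$, so it is infinitely connected, and so are all its iterated preimages. Every other component is an iterated preimage of $U_0$.

The components of $F^{-1}(U_0)$ other than $U_0$ lie in $X$. They are disks, except for one component $W_i\subset A_0$ in each $E_i$, $i\geq 1$. This component separates the two boundary circles of $A_0$, and $e(W_i)=a$ by \eqref{RH}. The map $F$ is a covering over $X$, so all the iterated preimages of the disks are disks.

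It remains to follow the preimages of $W_i$. If a component is inessential in $X$, then all its iterated preimages are inessential and have degree $1$ over it. If a component is essential in $A_j$, it has one preimage in each component of $X_1$ which covers $A_j$, with the degree of that covering. For $j\geq1$, two of these preimages are essential in $A_j$ and have degrees $b_j$ and $b_j^2$. For each $l>j$, two are essential in $A_l$ and have degree $1$. All the remaining ones are inessential and have degree $1$.

Starting from $W_i\subset A_0$, the degrees of the iterated preimages are therefore exactly the numbers $b_1^{i_1}\cdots b_k^{i_k}$. By \eqref{RH}, their connectivities are exactly the numbers $2+a\,b_1^{i_1}\cdots b_k^{i_k}$. Hence $\Sigma(f)=\Sigma$.
\end{proof}

\end{document}
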